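\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frob}{\operatorname{Frob}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Weil polynomials and Frobenius elements]{On Weil polynomials, virtual point counts, and Frobenius elements of Galois groups}
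\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field, $q\geq2$ an integer, and $\sigma\in\Gal_K$ an element that raises the roots of unity of order prime to $q$ to the $q$th power. We prove a converse to the Weil conjectures: if the characteristic polynomial of $\sigma$ on the Tate module of every abelian variety over $K$ is integral, is independent of $\ell\nmid q$, and has Weil $q$-numbers as roots, then $\sigma$ is a Frobenius element at a finite place. The result extends to all fields of characteristic zero, and finitely many primes $\ell$ suffice. We first construct the residue field from the action of $\sigma$ on a Fermat curve. We then construct the valuation from its action on abelian covers of the line branched at four points.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Frobenius elements and Weil elements}
Let $K$ be a field of characteristic zero, with algebraic closure $\overline K$ and absolute Galois group $\Gal_K$, and let $q\geq 2$ be an integer. We call $\sigma\in\Gal_K$ a \emph{Frobenius element of norm $q$} if there is a valuation ring $(\cO,\fm)$ of $\overline K$ such that
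\begin{equation}\label{frob}
\sigma(\cO)=\cO\qquad\text{and}\qquad \sigma(x)\equiv x^q\bmod\fm\quad\text{for all }x\in\cO.
\end{equation}
For a number field, these are the elements of positive degree in the Weil groups of the finite places.

A \emph{Weil $q$-number} of weight $w\in\Z_{\geq0}$ is an algebraic integer all of whose complex conjugates have absolute value $q^{w/2}$. For an abelian variety $A$, write $V_\ell A$ for its rational $\ell$-adic Tate module.

\begin{defi}\label{def}
Let $\Sigma$ be a nonempty set of primes not dividing $q$. We call $\sigma\in\Gal_K$ a \emph{$\Sigma$-Weil element of norm $q$} if it has the following properties.
\begin{enumerate}[(a)]
\item $\sigma(\zeta)=\zeta^q$ for every root of unity $\zeta$ of order prime to $q$.
\item For every abelian variety $A$ over $K$, the polynomial $\det(X-\sigma\mid V_\ell A)$ lies in $\Z[X]$ and is independent of $\ell\in\Sigma$.
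\item The roots of these polynomials are Weil $q$-numbers.
\end{enumerate}
We omit $\Sigma$ when it consists of all primes not dividing $q$.
\end{defi}

Over a number field, every Frobenius element of norm $q$ is a Weil element of norm $q$. This is due to Weil \cite{We48} for abelian varieties with good reduction, to Serre--Tate \cite{ST68} for potentially good reduction, and to Grothendieck \cite[Exp.~IX, \S4]{SGA7} in general. The weights $0$ and $2$ occur at places of bad reduction, which is why (c) does not prescribe the weight.

\subsection{A converse to the Weil conjectures}
Conditions (b) and (c) are the conditions that define a compatible system with Weil eigenvalues, imposed on a single element of $\Gal_K$. It is natural to ask whether any other element satisfies them. We know of no earlier answer, even for $K=\Q$, and we show that there is no such element.

\begin{thm}\label{main1}
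Let $K$ be a number field and $q\geq2$ an integer. An element of $\Gal_K$ is a Weil element of norm $q$ if and only if it is a Frobenius element of norm $q$.
\end{thm}

In particular, by Deligne \cite{De74}, a Weil element satisfies the Weil conjectures on the cohomology of every smooth projective variety over $K$ with good reduction at the places dividing $q$. The new implication in Theorem \ref{main1} holds over any field of characteristic zero and needs only finitely many primes $\ell$.

\begin{thm}\label{main2}
For every integer $q\geq 2$ there is an integer $n_0$ with the following property. Let $n\geq n_0$, let $\Sigma$ be the set of prime divisors of $q^n-1$, and let $K$ be a field of characteristic zero. If $\sigma\in\Gal_K$ is a $\Sigma$-Weil element of norm $q$, then
\begin{enumerate}[(i)]
\item $q$ is a prime power, and
\item there is a unique valuation ring of $\overline K$ satisfying \eqref{frob}.
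\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
Let $K$ be a field of characteristic zero. There is no Weil element of norm $q\geq 2$ in $\Gal_K$ whose eigenvalues on all abelian varieties over $K$ have weight one.
\end{cor}

\begin{remark}
Elements of norm $\pm1$, such as inertia elements and complex conjugations, are not treated here. We do not know whether $\Sigma$ can be replaced by an arbitrary single prime.
\end{remark}

\subsection{Earlier work and method}
Neukirch \cite{Ne69} characterized the decomposition groups of a number field by their Galois cohomology. That method does not apply to a single element, which generates a procyclic group. Tamagawa \cite{Ta97} used the Lefschetz trace formula to recognize the sections that come from points on a curve over a finite field. There the finite field is given, and the traces count actual points.

Closer to our problem is the theorem of Ellenberg--Larsen \cite{EL09} that a real-valued motivic measure which is nonnegative on all varieties is a point count over a finite field. Kraj\'\i\v cek \cite{Kr00} and Johnson \cite{Jo19} studied ``numbers of points modulo $n$'' over pseudofinite fields. In \cite{Jo19} they are attached to a generator of the Galois group, by regarding it as a limit of Frobenius elements.

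We use virtual point counts of the same kind. For a Weil element they are integers. They can be negative, even for a true Frobenius element, so the positivity used in \cite{EL09} is not available. We replace it by a bound for the sum of their squares, which comes from condition (c). The valuation is then obtained from an addition law for a Kummer character. This last step is in the spirit of rigid elements \cite{AEJ87} and flag functions \cite{BT02}, but we prove directly what we need.

\subsection{Organization of the article}
Section \ref{s2} introduces the virtual point counts and proves their integrality. In section \ref{s3}, the counts for a line with three marked points produce a finite field $k$. Those for a line with four marked points produce an integer-valued function on $\PP^3(k)$ with a known Radon transform. In section \ref{s4}, we show that this function is a short signed sum of lines. Section \ref{s5} examines the possible configurations of lines and deduces the addition law (Theorem \ref{addition}). In section \ref{s6}, we construct the valuation and prove the results above.

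\section{Virtual point counts}\label{s2}

\subsection{Change of the base field}

\begin{prop}\label{base}
Let $\sigma\in\Gal_K$ be a $\Sigma$-Weil element of norm $q$, let $n\geq1$, and let $F\subset\overline K$ be the fixed field of $\sigma^n$. Then $\sigma^n\in\Gal_F$ is a $\Sigma$-Weil element of norm $q^n$.
\end{prop}

\begin{proof}
Condition (a) is clear. An abelian variety over $F$ comes from an abelian variety $A$ over a finite extension $L\subset F$ of $K$. The characteristic polynomial of $\sigma^n$ on $V_\ell A$ divides the one on $V_\ell(\Res_{L/K}A)$, so its roots are Weil $q^n$-numbers. It remains to show that for each $\delta=\sigma^{nj}$, $j\geq1$, the trace $\Tr(\delta\mid V_\ell A)$ is rational and independent of $\ell\in\Sigma$.

Let $g$ run through representatives of $\Gal_K/\Gal_L$, and let $\delta_1=\delta,\delta_2,\dots,\delta_s$ be those $g^{-1}\delta g$ that lie in $\Gal_L$. If $\phi$ is the permutation character of $\Gal_L$ attached to a finite extension $L'/L$, then
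\begin{equation}\label{ind}
\sum_{i}\phi(\delta_i)\Tr(\delta_i\mid V_\ell A)
\end{equation}
is the trace of $\delta$ on $V_\ell(\Res_{L'/K}A_{L'})$. Hence it is rational and independent of $\ell$. By Artin's induction theorem, the same holds for every locally constant class function $\phi:\Gal_L\to\Q$ with $\phi(h^u)=\phi(h)$ for all $u\in\widehat\Z^\times$.

The set $C=\{h\delta^uh^{-1}:h\in\Gal_L,\ u\in\widehat\Z^\times\}$ is compact. We can therefore choose such a $\phi$ with value $1$ on $C$ and value $0$ at each $\delta_i\notin C$. Suppose $\delta_i=h\delta^uh^{-1}$. Then $\delta^u$ and $\delta$ agree on roots of unity. By (a), $\delta$ acts with order $e$ on the roots of unity of order dividing $q^{nje}-1$, for every $e\geq1$. Hence $u=1$. Thus \eqref{ind} is $\Tr(\delta\mid V_\ell A)$ times a positive integer independent of $\ell$.
\end{proof}

From here to the end of section \ref{s5}, we work in the following setting.
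\begin{itemize}
\item $Q\geq100$ is an integer, $N:=Q-1$, and $\Sigma$ is the set of prime divisors of $N$.
\item $F$ has characteristic zero, and $\gamma\in\Gal_F$ is a $\Sigma$-Weil element of norm $Q$ with fixed field $F$.
\item $\mu$ is the group of $N$th roots of unity, which lies in $F$ by (a), and $M:=\mu\cup\{0\}$.
\item $r:F\to M$ is the multiplicative map given by $r(0)=0$ and $r(y^N)=\gamma(y)/y$ for $y\in\overline F{}^\times$ with $y^N\in F$.
\end{itemize}
Condition (a) gives $r(\zeta)=\zeta$ for $\zeta\in\mu$.

\subsection{Kummer covers and the transfer principle}\label{s2.2}
Let $m\in\{3,4\}$. Put $\PP^{m-1}(M):=(M^m\setminus\{0\})/\mu$ and $T:=\mu^m/\mu\subset \PP^{m-1}(M)$. We call a two-dimensional subspace $W\subset F^m$ \emph{generic} if all its Pl\"ucker coordinates are nonzero. The line $\PP(W)$ then meets the coordinate hyperplanes in distinct points $P_1,\dots,P_m$. Their complement $U_W$ lies in the torus $\mathbb G_{\mathrm m}^m/\mathbb G_{\mathrm m}$. Let $Y_W$ be the preimage of $U_W$ under the $N$th power map of this torus. It is a geometrically connected $T$-torsor over $U_W$, and its inertia group at $P_i$ is the $i$th factor $\mu$.

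Fix $\ell\in\Sigma$, finitely many generic $W$, and finitely many $x\in F$, including $-1$ and coordinates for the $P_i$. All these data are defined over a finitely generated subfield $K_0\subset F$ containing $\mu$. For $g\in\Gal_{K_0}$, let $\kappa(g)\in\Z_\ell^\times$ be the cyclotomic character, and define $r_g(x)$ as above with $g$ in place of $\gamma$. Put
\begin{align*}
\nu_W(t;g)&:=\frac1{|T|}\sum_i(-1)^i\Tr\big(g^{-1}\circ(t^{-1})^*\mid H^i_c(Y_{W,\overline F},\Q_\ell)\big)&&\text{for }t\in T,\\
\nu_W(a;g)&:=\#\{i: r_g(P_i)=a\}&&\text{for }a\in\PP^{m-1}(M)\setminus T.
\end{align*}

These are continuous class functions of $g$. They factor through $\pi_1(\Spec R)$, where $R$ is a normal finitely generated ring with fraction field $K_0$, in which $N$ is invertible and over which all the data have good reduction. Let $v$ be a closed point of $\Spec R$, with residue field $k_v$ of order $q_v$. Put $d_v:=(q_v-1)/N$, and define the power residue symbol $r_v:k_v\to M$ by $r_v(x)\equiv x^{d_v}$. At the arithmetic Frobenius $g=\Frob_v$ we have $\kappa(g)=q_v$ and $r_g(x)=r_v(x)$, and the Lefschetz trace formula gives
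\begin{equation}\label{count}
\nu_W(a;\Frob_v)=\#\{w\in\PP(W)(k_v): r_v(w)=a\}\qquad\text{for }a\in\PP^{m-1}(M).
\end{equation}

The Frobenius classes are dense in $\pi_1(\Spec R)$ by the Chebotarev density theorem \cite[Chap.~9]{Se12}. Hence a closed condition on the values of the above functions that holds at every $\Frob_v$ also holds at $\gamma$. We refer to this as \emph{transfer}. It replaces $q_v$ by $Q$, $d_v$ by $1$, and $r_v$ by $r$.

\subsection{Integrality and purity}

\begin{prop}\label{integral}
For $a\in\PP^{m-1}(M)$, the number $\nu_W(a):=\nu_W(a;\gamma)$ is an integer independent of $\ell\in\Sigma$. Moreover, $\sum_a\nu_W(a)=Q+1$.
\end{prop}

\begin{proof}
For the first assertion we may assume $a=t\in T$. Let $Y'$ be the curve $\{y:ty^N\in U_W\}$ over $F$. If $\eta^N=t$, then $\gamma(\eta)=t\eta$, and $y\mapsto\eta y$ identifies $Y'$ with $Y_W$ over $\overline F$. It follows that $|T|\,\nu_W(t;\gamma)$ is the alternating trace of $\gamma^{-1}$ on $H^*_c(Y'_{\overline F},\Q_\ell)$. This trace is
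$$1+Q-\Tr(\gamma\mid V_\ell J')-\#\{\text{points at infinity of }Y'\text{ fixed by }\gamma\},$$
where $J'$ is the Jacobian of the smooth compactification of $Y'$. By (b), $\nu_W(t;\gamma)$ lies in $\Z[1/N]$ and is independent of $\ell$. By \eqref{count} and transfer, it lies in $\Z_\ell$ for every $\ell\mid N$. So it is an integer. The second assertion also follows from \eqref{count} by transfer.
\end{proof}

We write a complex character of $T$ as $\chi=(\chi_1,\dots,\chi_m)$, where the $\chi_i$ are characters of $\mu$ with trivial product. For a function $\nu$ on $\PP^{m-1}(M)$ or on $T$, put $\widehat\nu(\chi):=\sum_{t\in T}\nu(t)\chi(t)$.

\begin{prop}\label{pure}
Let $W\subset F^4$ be generic.
\begin{enumerate}[(i)]
\item We have $|\widehat\nu_W(\chi)|\leq4Q$ for all $\chi$.
\item If all $\chi_i\neq1$, then either $|\widehat\nu_W(\chi)|\leq2\sqrt Q$, or $\widehat\nu_W(\chi)=(Q+1)\zeta$ for a root of unity $\zeta$.
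\end{enumerate}
\end{prop}

\begin{proof}
Embed $\overline\Q\subset\C$ in $\overline\Q_\ell$. Then $\widehat\nu_W(\chi)$ is the alternating trace of $\gamma^{-1}$ on the $\chi$-part of $H_c^*(Y_{W,\overline F},\overline\Q_\ell)$. This part is the compactly supported cohomology of a rank one local system on $U_W$, so it has total dimension at most $4$. By (c) and Poincar\'e duality, the eigenvalues are Weil $Q$-numbers of weight $0$, $1$ or $2$. This proves (i).

If all $\chi_i\neq1$, the $\chi$-part is two-dimensional and equals the $\chi$-part of $H^1$ of the compactified curve. Let $\alpha,\beta$ be the eigenvalues, of weights $w\leq w'$. By Poincar\'e duality,
$$\widehat\nu_W(\chi)=-\alpha-\beta,\qquad \widehat\nu_W(\overline\chi)=-Q/\alpha-Q/\beta.$$
These two numbers are complex conjugate, because $\nu_W$ is integer-valued. Hence
$$\alpha(1-Q^{1-w})+\beta(1-Q^{1-w'})=0.$$
If one weight is $1$, then so is the other. If $w=w'\neq1$, then $\alpha+\beta=0$. If $(w,w')=(0,2)$, then $\beta=Q\alpha$, and $\alpha$ is a root of unity by Kronecker's theorem.
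\end{proof}

In the second case of (ii), we say that $\chi$ is \emph{impure} for $W$. As $\nu_W$ is integer-valued, the set of impure characters is stable under Galois conjugation.

\section{The residue field and the Radon transform}\label{s3}

\subsection{A field structure on $M$}
Let $v$ be as in subsection \ref{s2.2}. For $a\in M$, let $e_a$ be the sum of the elements of $r_v^{-1}(a)$ in the group ring of the additive group of $k_v$. The $e_a$ form a basis of the subring fixed by the $N$th powers in $k_v^\times$ (a cyclotomic Schur ring), and $e_0$ is the identity. Write
$$e_ae_b=\sum_{c\in M}s_v(a,b;c)\,e_c.$$
Let $W_0=\{x+y=z\}\subset F^3$. For $a,b,c\in\mu$ we have
$$s_v(a,b;c)=\nu_{W_0}\big((a:b:c);\Frob_v\big),\qquad s_v(a,b;0)=\begin{cases}d_v&\text{if }b=r_v(-1)a,\\0&\text{otherwise.}\end{cases}$$
Define integers $s(a,b;c)$ by the same formulas with $\gamma$ in place of $\Frob_v$, keeping $e_0$ as the identity.

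\begin{prop}\label{field}
For $a,b\in M$, there is exactly one $c\in M$ with $s(a,b;c)\neq0$, and for it $s(a,b;c)=1$. With $a+b:=c$ and the given multiplication, $M$ is a field in which $r(-1)=-1$. In particular, $Q$ is a prime power.
\end{prop}

\begin{proof}
The transforms of $\nu_{W_0}(\,\cdot\,;\Frob_v)$ are Jacobi sums over $k_v$. The trivial character gives $q_v-2$. The $3(N-1)$ characters with exactly one trivial component give absolute value $1$. The other $(N-1)(N-2)$ give absolute value $\sqrt{q_v}$. By Parseval's identity and transfer,
$$N^2\sum_{t\in T}\nu_{W_0}(t)^2=(Q-2)^2+3(N-1)+(N-1)(N-2)Q=N^2(N-1).$$
We also have $\sum_{t\in T}\nu_{W_0}(t)=Q-2=N-1$. Hence $\sum_t\nu_{W_0}(t)(\nu_{W_0}(t)-1)=0$, and the integers $\nu_{W_0}(t)$ are all $0$ or $1$.

The augmentation sends $e_0$ to $1$ and the other $e_a$ to $d_v$. By transfer, $\sum_cs(a,b;c)=1$, which proves the first assertion. Commutativity and associativity of the ring, and the relations $s_v(ua,ub;uc)=s_v(a,b;c)$ for $u\in\mu$, are polynomial identities in the structure constants. They transfer to the commutative, associative and distributive laws in $M$. Finally, $a+r(-1)a=0$.
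\end{proof}

We denote this field by $k$. From now on, sums of elements of $M$ are taken in $k$. For $t\in k^\times$, we write $[t]$ for $t$ viewed in $F$. Thus $t\mapsto[t]$ is a multiplicative section of $r:F^\times\to k^\times$.

\subsection{Sums over planes}
Let $m=4$ from now on. If $W$ is generic, then so is its orthogonal complement $W^\perp$ for the standard dot product. For a subset $S\subset\PP^3(k)$, put $\nu(S):=\sum_{a\in S}\nu(a)$.

\begin{prop}\label{radon}
For generic $W\subset F^4$ and $b\in\PP^3(k)$, the plane $b^\perp$ satisfies
$$\nu_W(b^\perp)=1+Q\,\nu_{W^\perp}(b).$$
\end{prop}

\begin{proof}
Lift $b$ to $M^4$. We count the pairs $(w,y)\in W(k_v)\times k_v^4$ with $w\cdot y=0$ and $r_v(y)=b$ in two ways. For a given $y$, there are $q_v^2$ choices of $w$ if $y\in W^\perp(k_v)$, and $q_v$ choices otherwise. So the number of pairs is
$$q_vd_v^{\#\{i:\,b_i\neq0\}}+(q_v^2-q_v)\,d_v\,\nu_{W^\perp}(b;\Frob_v).$$

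The number of $w$ with $r_v(w)=a\in M^4$ is $1$ if $a=0$, and $d_v\nu_W(a;\Frob_v)$ otherwise. For each such $w$, the number of $y$ is $d_v^{\#\{i:\,a_i=0\neq b_i\}}$ times the coefficient of $e_0$ in $\prod_ie_{a_ib_i}$. This coefficient is a polynomial in the structure constants. Under transfer it becomes $1$ if $a\cdot b=0$ in $k$, and $0$ otherwise. We obtain $1+N\nu_W(b^\perp)=Q+QN\nu_{W^\perp}(b)$.
\end{proof}

For $\chi$ with all $\chi_i\neq1$, consider the Jacobi sum
$$j(\chi):=\sum_{t\in T,\ t_1+\dots+t_4=0}\chi(t)=\frac{g(\chi_1)g(\chi_2)g(\chi_3)g(\chi_4)}{Q},$$
where the $g(\chi_i)$ are Gauss sums over $k$. It has absolute value $Q$. We call $\chi$ \emph{supersingular} if $j(\chi)/Q$ is a root of unity.

\begin{cor}\label{impss}
A character that is impure for a generic $W$ is supersingular.
\end{cor}

\begin{proof}
Multiply the identity of Proposition \ref{radon} by $\overline\chi(b)$ and sum over $b\in T$. The sum of $\overline\chi(b)$ over the $b\in T$ with $a\cdot b=0$ equals $\chi(a)j(\overline\chi)$ if $a\in T$. It vanishes if some $a_i=0$, since $\chi_i\neq1$. Hence
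$$j(\overline\chi)\,\widehat\nu_W(\chi)=Q\,\widehat\nu_{W^\perp}(\overline\chi).$$
If $\chi$ is impure for $W$, then $|\widehat\nu_{W^\perp}(\overline\chi)|=Q+1$, so $\overline\chi$ is impure for $W^\perp$. Therefore $j(\overline\chi)/Q$ is a root of unity, and so is its conjugate $j(\chi)/Q$.
\end{proof}

\section{Decomposition into lines}\label{s4}
Write $Q=p^f$. In sections \ref{s4} and \ref{s5}, implied constants depend only on $p$ and $\varepsilon$, and ``$Q$ large'' means large in terms of $p$.

\subsection{Supersingular Jacobi sums}
We use the standard criterion for supersingularity that comes from Stickelberger's theorem; compare \cite{SK79}.

\begin{prop}\label{sscount}
For every $\varepsilon>0$, there are $O(Q^{2+\varepsilon})$ supersingular characters.
\end{prop}

\begin{proof}
For $a\in\Z/N$, put $\theta(a):=\sum_{h=0}^{f-1}(\{p^ha/N\}-\frac12)$, where $\{\cdot\}$ is the fractional part. Let $\theta_a$ be the function $t\mapsto\theta(ta)$ on $(\Z/N)^\times$. Inner products are taken for the uniform probability measure on this group.

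Let $\omega$ be the Teichm\"uller character of $k^\times$ for a prime above $p$. By Stickelberger's theorem \cite[\S6.2]{Wa97}, $g(\omega^{-a})$ has valuation $\theta(a)+f/2$ at this prime, where $p$ has valuation $1$. If $(\omega^{-a_1},\dots,\omega^{-a_4})$ is supersingular, then so are its Galois conjugates. Hence
\begin{equation}\label{theta}
\theta_{a_1}+\theta_{a_2}+\theta_{a_3}+\theta_{a_4}=0.
\end{equation}
We need two estimates. Below, $\varphi$ is Euler's function and $\tau$ is the divisor function.

First, \emph{if $a$ has order $D\geq Q^{3/5}$ and $Q$ is large, then $\|\theta_a\|\geq1$.} As $t$ varies, $x=\{ta/N\}$ is uniformly distributed over the fractions in $[0,1)$ with exact denominator $D$. The base $p$ digits $\delta_1,\delta_2,\dots$ of $x$ have period $f$, and
$$\theta_a(t)=\frac1{p-1}\sum_{i=1}^f\Big(\delta_i-\frac{p-1}2\Big).$$
Multiplication by $p$ permutes these fractions and shifts their digits. So any two of $\delta_1,\dots,\delta_f$ are distributed like $\delta_1,\delta_{1+s}$ for some $s\leq f/2$. Prescribing these two digits confines $x$ to a union of at most $p\sqrt Q$ intervals. An interval of length $\lambda$ contains $\lambda\varphi(D)+O(\tau(D))$ of the fractions. Hence the digits are uniform and pairwise independent, up to an error $O(\sqrt Q\,\tau(D)/\varphi(D))=O(Q^{-1/20})$. Therefore
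$$\|\theta_a\|^2=\frac{f(p+1)}{12(p-1)}+O(f^2Q^{-1/20}),$$
which is at least $1$ for large $Q$.

Second, \emph{every function $u$ on $(\Z/N)^\times$ satisfies}
\begin{equation}\label{bessel}
\sum_{b\in\Z/N}|\langle u,\theta_b\rangle|^2=O(Q^\varepsilon\|u\|^2).
\end{equation}
Indeed, write $\{x/N\}-\frac12=\sum_{-N/2<j\leq N/2}\beta_je^{2\pi ijx/N}$ for $x\in\Z/N$. Then $|\beta_0|=1/(2N)$, and $|\beta_j|\leq1/|j|$ for $j\neq0$. Let $\Phi(y)$ be the inner product of $u$ with $t\mapsto e^{2\pi ity/N}$. We have
$$\sum_{y\in\Z/N}|\Phi(y)|^2=\frac N{\varphi(N)}\|u\|^2,\qquad \langle u,\theta_b\rangle=\sum_{h,j}\overline{\beta_j}\,\Phi(jp^hb).$$
Multiplication by $jp^h$ on $\Z/N$ is $\gcd(j,N)$-to-one. By the triangle inequality, the square root of the left side of \eqref{bessel} is at most
$$f\Big(\frac N{\varphi(N)}\Big)^{1/2}\|u\|\sum_j|\beta_j|\gcd(j,N)^{1/2}.$$
The last sum is $O(\tau(N)\log N)$, and \eqref{bessel} follows.

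Now we count the solutions of \eqref{theta} with $\sum a_i=0$. At most $(\tau(N)Q^{3/5})^3=O(Q^2)$ of them have all $a_i$ of order less than $Q^{3/5}$. In every other solution, some $a_i$ has $\|\theta_{a_i}\|\geq1$. By \eqref{theta}, some $j\neq i$ then satisfies $|\langle\theta_{a_i},\theta_{a_j}\rangle|\geq\frac13\|\theta_{a_i}\|^2$. Given $a_i$, the bound \eqref{bessel} leaves $O(Q^\varepsilon)$ choices for $a_j$. There are $N$ choices for the remaining pair.
\end{proof}

\begin{cor}\label{L2}
For $Q$ large, every generic $W\subset F^4$ satisfies $\sum_a\nu_W(a)^2\leq Q^{11/10}$.
\end{cor}

\begin{proof}
The sum equals $4+N^{-3}\sum_\chi|\widehat\nu_W(\chi)|^2$. By Corollary \ref{impss} and Proposition \ref{sscount}, only $O(Q^{2+\varepsilon})$ characters are impure or have a trivial component. Proposition \ref{pure} then bounds the sum by $O(Q^{1+\varepsilon})$.
\end{proof}

\subsection{Signed sums of lines}
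Put $B:=Q^{1/10}$, and write $1_L$ for the indicator function of a line $L\subset\PP^3(k)$. The next statement resembles results on small weight words in the codes of projective planes, such as \cite{SW18}. Our congruence holds modulo $Q$ rather than $p$, which allows a short proof.

\begin{prop}\label{lines}
Let $Q$ be large, $h\in\Z$, and $\nu:\PP^3(k)\to\Z$. Suppose that $\nu(\PP^3(k))=h(Q+1)$, that $\nu(\Pi)\equiv h\bmod Q$ for every plane $\Pi$, and that $\sum_a\nu(a)^2\leq BQ$. Then $\nu=\sum_Lc_L1_L$ with integers $c_L$ such that $\sum_L|c_L|\leq2B$.
\end{prop}

\begin{proof}
Suppose that the support $Z$ of $\nu$ is nonempty. We have $|Z|\leq\sum_a|\nu(a)|\leq BQ$, so $|h|\leq B$. Call a plane $\Pi$ \emph{heavy} if $\nu(\Pi)\neq h$. A heavy plane has $|\nu(\Pi)|\geq Q-B$, so it contains at least $Q/(4B)$ points of $Z$ by Cauchy--Schwarz.

A point lies on $Q^2+Q+1$ planes, and two distinct points lie on $Q+1$ planes. Hence, for $y\in Z$,
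$$\sum_{\Pi\ni y}(\nu(\Pi)-h)=Q^2\nu(y)+hQ.$$
The right side has absolute value at least $Q^2/2$, and each term on the left has absolute value at most $2BQ$. So there are at least $Q/(4B)$ heavy planes.

Each heavy plane contains at least $Q^2/(32B^2)$ ordered pairs of distinct points of $Z$, and there are at most $B^2Q^2$ such pairs in all. So some line $L$ lies in at least $Q/(128B^5)$ heavy planes $\Pi$. The sets $\Pi\setminus L$ are disjoint, so one of them satisfies $\sum_{a\in\Pi\setminus L}|\nu(a)|\leq128B^6$. It follows that
$$|\nu(L)|\geq Q-B-128B^6\geq\tfrac9{10}Q.$$

Let $\epsilon$ be the sign of $\nu(L)$. Replacing $\nu$ by $\nu-\epsilon1_L$ lowers $\sum_a\nu(a)^2$ by $2|\nu(L)|-Q-1\geq Q/2$. The new function satisfies the hypotheses with $h-\epsilon$ in place of $h$. After at most $2B$ such steps we reach zero.
\end{proof}

\section{An addition law for the Kummer character}\label{s5}

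\begin{thm}\label{addition}
Let $Q$ be large, and let $x_1,x_2,x_3\in F^\times$ satisfy $x_1+x_2+x_3=0$. Then, in $k$, either $r(x_1)+r(x_2)+r(x_3)=0$, or $r(x_i)+r(x_j)=0$ for some $i\neq j$.
\end{thm}

The proof occupies this section. We assume that none of the four sums vanishes and derive a contradiction.

\subsection{Setup}
Let $W\subset F^4$ be spanned by $(1,0,1,1)$ and $(0,1,x_2,-x_3)$. It is generic, and its Pl\"ucker coordinates $p_{ij}=-p_{ji}$ satisfy
$$p_{12}p_{34}=x_1,\qquad -p_{13}p_{24}=x_2,\qquad p_{14}p_{23}=x_3.$$
We have $P_i=(p_{i1}:\dots:p_{i4})$. So the points $z_i:=r(P_i)\in\PP^3(k)$ are the rows of the alternating matrix $(r(p_{ij}))$.

Call a point of $\PP^3(k)$ a \emph{face point}, an \emph{edge point} or a \emph{vertex} if exactly one, two or three of its coordinates vanish. Each $z_i$ is a face point. Outside $T$, the function $\nu:=\nu_W$ equals $1$ at the $z_i$ and $0$ elsewhere. Our assumption has two consequences.
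\begin{enumerate}[(G1)]
\item No line contains three of the $z_i$. Indeed, the determinant of $(r(p_{ij}))$ is the square of its Pfaffian $r(x_1)+r(x_2)+r(x_3)$.
\item The line through two of the $z_i$ contains no edge point or vertex. Indeed, up to sign, five of its Pl\"ucker coordinates are products of nonzero entries of the matrix, and the sixth is a sum of two of the $r(x_i)$.
\end{enumerate}

Propositions \ref{integral}, \ref{radon} and \ref{lines} and Corollary \ref{L2} give
$$\nu=\sum_{L\in\cL}c_L1_L,\qquad c_L\neq0,\qquad\sum_L|c_L|\leq2B,\qquad\sum_Lc_L=1,$$
for a set $\cL$ of lines. The function $\nu$ equals $c_L$ at all but at most $2B$ points of $L$, so no $L\in\cL$ lies in a coordinate plane. Proposition \ref{radon} gives $\nu_{W^\perp}=\sum_Lc_L1_{L^\perp}$, so the same is true of the lines $L^\perp$. This means that no $L\in\cL$ contains a vertex.

Define the \emph{type} of $L\in\cL$ to be its number of edge points. A line of type $0$, $1$ or $2$ has $4$, $2$ or $0$ face points, respectively. A line of type $2$ joins two opposite edges of the coordinate tetrahedron.

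Given $\chi$, attach to each point of $L\setminus T$ a \emph{local character}, namely the product of the $\chi_i$ over the coordinates that vanish there. Weil's bound for multiplicative character sums on the line gives
\begin{equation}\label{weil}
|\widehat{1_L}(\chi)|\leq(2-\operatorname{type}L)\sqrt Q\qquad\text{if some local character is nontrivial.}
\end{equation}

\subsection{The configuration of lines}
Let $\cL'\subset\cL$ consist of the lines of type $0$ or $1$, and put $\nu':=\sum_{L\in\cL'}c_L1_{L\cap T}$.

\begin{lem}\label{four}
We have $\sum_{L\in\cL'}c_L^2\leq4$.
\end{lem}

\begin{proof}
All but at most $7N^2$ characters satisfy $\chi_i\neq1$ and $\chi_i\chi_j\neq1$ for all $i\neq j$. For such $\chi$, the bound \eqref{weil} gives $\widehat{\nu'}(\chi)=\widehat\nu(\chi)$ and $|\widehat\nu(\chi)|\leq4B\sqrt Q<Q+1$. Proposition \ref{pure}(ii) improves this to $|\widehat{\nu'}(\chi)|\leq2\sqrt Q$.

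For a given $L\in\cL'$, at most $N$ characters have all local characters trivial. Hence $|\widehat{\nu'}(\chi)|\leq4B\sqrt Q$ with at most $2BN$ exceptions, and $|\widehat{\nu'}(\chi)|\leq2BQ$ always. Parseval's identity gives $\sum_t\nu'(t)^2\leq4Q+O(B^3)$. Distinct lines share at most one point, so also $\sum_t\nu'(t)^2=Q\sum_{L\in\cL'}c_L^2+O(B^2)$. The lemma follows for large $Q$.
\end{proof}

\begin{lem}\label{config}
The set $\cL'$ consists of two lines $L_1,L_2$ of type $0$ with coefficient $1$ and two lines $L_3,L_4$ of type $1$ with coefficient $-1$. Moreover, $\cL$ contains a line of type $2$.
\end{lem}

\begin{proof}
Call $L\in\cL'$ positive or negative according to the sign of $c_L$. Lines of type $2$ have no face points, so the values of $\nu$ at face points give three facts. Each $z_i$ lies on a positive line. Each face point of a negative line lies on a positive line. Each face point of a positive line, other than the $z_i$, lies on a negative line.

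By (G1), there are at least two positive lines. So Lemma \ref{four} shows that $|\cL'|\leq4$ and that all coefficients on $\cL'$ are $\pm1$. If no positive line contained two of the $z_i$, there would be four positive lines and no negative line. This is impossible, because each of the four would have a face point other than the $z_i$.

So some positive line contains two of the $z_i$. It has type $0$ by (G2). Its two other face points are not among the $z_i$, by (G1), and so they lie on two distinct negative lines. Hence there are exactly two positive and two negative lines. Both positive lines contain two of the $z_i$, so both have type $0$.

A negative line now has at most two face points, so it has type $1$. Its edge point lies on neither positive line, and $\nu$ vanishes there. So this point lies on a line of type $2$ in $\cL$.
\end{proof}

\subsection{Completion of the proof}
After renumbering the coordinates, we may assume that the set $\cL''$ of lines in $\cL$ joining the edges $\{a_1=a_2=0\}$ and $\{a_3=a_4=0\}$ is nonempty. Consider
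$$\pi:T\to k^\times\times k^\times,\qquad a\mapsto(a_1/a_2,\,a_3/a_4).$$
For $L\in\cL''$, the set $L\cap T$ is a fiber $\pi^{-1}(y_L)$, and the points $y_L$ are distinct.

We regard a character $\psi=(\alpha,\beta)$ of $k^\times\times k^\times$ also as the character $(\alpha,\overline\alpha,\beta,\overline\beta)$ of $T$. Let $\Psi$ be the set of $\psi$ for which $\alpha$, $\beta$, $\alpha\beta$ and $\alpha\overline\beta$ are all nontrivial. It is stable under Galois conjugation and omits at most $4N$ characters. Put $\xi(\psi):=\sum_{L\in\cL''}c_L\psi(y_L)$. For $\psi\in\Psi$, the bound \eqref{weil} gives
$$\widehat\nu(\psi)=N\xi(\psi)+\widehat{\nu'}(\psi),\qquad|\widehat{\nu'}(\psi)|\leq6\sqrt Q.$$

If $\psi\in\Psi$ is not impure, then all conjugates of the algebraic integer $\xi(\psi)$ have absolute value at most $8\sqrt Q/N<1$, so $\xi(\psi)=0$. If $\psi\in\Psi$ is impure, write $\widehat\nu(\psi)=(Q+1)\zeta$. Then
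$$N(\xi(\psi)-\zeta)=2\zeta-\widehat{\nu'}(\psi).$$
The same argument gives $\xi(\psi)=\zeta$, and hence $|\widehat{\nu'}(\psi)|=2$.

Since $\cL''\neq\emptyset$, Parseval's identity gives $\sum_\psi|\xi(\psi)|^2\geq N^2$. The characters outside $\Psi$ contribute at most $16B^2N$. So at least $N^2-16B^2N$ characters in $\Psi$ are impure, and
\begin{equation}\label{small}
|\widehat{\nu'}(\psi)|=2\quad\text{for all but at most $16B^2N$ characters $\psi$.}
\end{equation}

We now estimate
$$S:=\frac1{N^2}\sum_\psi\widehat{\nu'}(\psi)\,\overline{\widehat{1_{L_1}}(\psi)}=\sum_{i=1}^4c_{L_i}\,\#\{(a,a')\in(L_i\cap T)\times(L_1\cap T):\pi(a)=\pi(a')\}$$
in two ways. We have $|\widehat{\nu'}(\psi)|\leq4Q$ for all $\psi$, and $|\widehat{1_{L_1}}(\psi)|\leq2\sqrt Q$ for $\psi\neq1$ by \eqref{weil}. With \eqref{small}, the first expression gives $S=O(B^2\sqrt Q)=O(Q^{7/10})$.

For the second expression, extend $\pi$ to a map from each $L_i$ to $\PP^1\times\PP^1$. As $L_1$ has type $0$, it maps isomorphically onto the graph of a M\"obius transformation that avoids $\{0,\infty\}^2$. A line of type $1$ maps isomorphically onto a horizontal or vertical line if its edge point has $a_1=a_2=0$ or $a_3=a_4=0$. Otherwise it maps isomorphically onto the graph of a M\"obius transformation that meets $\{0,\infty\}^2$. In each case its image meets that of $L_1$ in at most two points. So $L_3$ and $L_4$ together contribute at least $-4$, while $L_1$ contributes $Q-3$ and $L_2$ contributes at least $0$. Hence $S\geq Q-7$.

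For large $Q$ the two estimates are incompatible. This proves Theorem \ref{addition}.\qed

\section{Proof of Theorems \ref{main1} and \ref{main2}}\label{s6}

\subsection{Construction of the valuation}

\begin{prop}\label{valuation}
Let $F$ be a field and $k$ a finite field with at least $100$ elements. Let $r:F^\times\to k^\times$ be a homomorphism with $r(-1)=-1$ and with a multiplicative section $t\mapsto[t]$. Suppose that $r$ satisfies the conclusion of Theorem \ref{addition}. Then $F$ has a valuation ring with residue field isomorphic to $k$.
\end{prop}

\begin{proof}
Let $x,y\in F^\times$ with $r(x)\neq\pm r(y)$. By hypothesis, $r(x-y)$ is one of the three distinct elements
$$r(x),\qquad r(x)-r(y),\qquad -r(y).$$
We write $x\succ y$, $x\sim y$ or $x\prec y$ accordingly, and $x\succeq y$ in the first two cases. These relations are invariant under multiplication by $F^\times$, and $x\succ y$ is equivalent to $y\prec x$.

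\emph{Step 1: transitivity for independent triples.} Call $x_1,x_2,x_3$ \emph{independent} if the $\rho_i:=r(x_i)$ satisfy no nontrivial linear relation with coefficients in $\{0,\pm1\}$. Up to sign, there are $13$ such relations. If $\succeq$ is not transitive on an independent triple, we may number it so that $x_1\succeq x_2\succeq x_3\succ x_1$. Then
$$r(x_1-x_2)\in\{\rho_1,\rho_1-\rho_2\},\qquad r(x_2-x_3)\in\{\rho_2,\rho_2-\rho_3\},\qquad r(x_3-x_1)=\rho_3.$$
By independence, no sum of two or three of these values vanishes. This contradicts the hypothesis.

\emph{Step 2: $[t]\sim1$ for all $t\neq\pm1$.} Let $S\subset S'$ be the sets of $t\in k^\times\setminus\{\pm1\}$ with $[t]\succ1$ and with $[t]\succeq1$, respectively. Suppose that $t\in S$. For $u\in S'$ we have $[tu]\succ[u]\succeq1$, and this triple is independent for all but at most $13$ values of $u$. By Step 1, $|tS'\setminus S|\leq13$.

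Hence $|S'|\leq|S|+13$, and $|tS\cap S|\geq|S|-13$ for all $t$ in the disjoint union $S\cup S^{-1}$. Since $\sum_{t\in k^\times}|tS\cap S|=|S|^2$, we get $2(|S|-13)\leq|S|$, that is, $|S|\leq26$. Then $|k^\times|\leq2+|S^{-1}|+|S'|\leq67$, which is false. So $S$ is empty, and the claim follows.

\emph{Step 3: the value group.} Let $x,y\in F^\times$. The relation between $x$ and $y[u]$ is the same for all $u$ for which it is defined. Indeed, given two such values $u,u'$, choose $u''$ so that $x,y[u],y[u'']$ and $x,y[u'],y[u'']$ are both independent, and apply Steps 1 and 2.

We use this to extend $\succeq$ to all pairs. Any triple becomes independent after multiplying its members by suitable elements $[t]$. So $\succeq$ is a total preorder on $F^\times$, invariant under multiplication. It defines a homomorphism $x\mapsto|x|$ onto a totally ordered group, and $|[t]|=|-1|=1$. For $r(x)\neq\pm r(y)$ we have
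\begin{equation}\label{rule}
r(x+y)=\begin{cases}r(x)&\text{if }|x|>|y|,\\ r(x)+r(y)&\text{if }|x|=|y|.\end{cases}
\end{equation}
In the second case, suppose also that $r(y)\neq-2r(x)$. Then $r(x+y)\neq\pm r(x)$ and $r((x+y)-x)=r(x+y)-r(x)$, so
\begin{equation}\label{rule2}
|x+y|=|x|.
\end{equation}

\emph{Step 4: the ultrametric inequality.} Suppose that $z=x+y\neq0$ and $|z|>|x|\geq|y|$. Put $x'=x[t]$. For all but at most seven values of $t$, the rules \eqref{rule} and \eqref{rule2} give $r(z+x')=r(z)$, $|x+x'|=|x|$, and
$$r(z+x')=r\big((x+x')+y\big)\in\{r(x)+r(x'),\ r(x)+r(x')+r(y)\}.$$
This can hold for at most two values of $t$, a contradiction. So $|\cdot|$ is a valuation, with $|0|=0$. Let $(\cO_F,\fm_F)$ be its ring.

\emph{Step 5: the residue field.} Define $\rho:\cO_F\to k$ to be $r$ on units and $0$ on $\fm_F$. It is multiplicative and surjective. Let $x\in\cO_F$, and let $y$ be a unit with $r(y)\notin\{\pm\rho(x),-2\rho(x)\}$. By \eqref{rule}, \eqref{rule2} and Step 4, $x+y$ is a unit and $r(x+y)=\rho(x)+r(y)$.

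Given $x,x'\in\cO_F$, choose $t$ so that this applies to the pairs $(x+x',[t])$, $(x',[t])$ and $(x,x'+[t])$. Then $\rho(x+x')+t=\rho(x)+\rho(x')+t$. So $\rho$ is a surjective ring homomorphism with kernel $\fm_F$.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
Put $Q=q^n$ and $\gamma=\sigma^n$, and let $F$ be the fixed field of $\gamma$. If $Q\geq100$, then Proposition \ref{base} puts us in the setting of section \ref{s2}. By Proposition \ref{field}, $q$ is a power of a prime $p$. This proves (i).

Choose $n_0$ so that $Q\geq100$ and $Q$ is large in the sense of sections \ref{s4} and \ref{s5} for all $n\geq n_0$. This choice depends only on $q$. By Theorem \ref{addition} and Proposition \ref{valuation}, $F$ has a valuation ring $\cO_F$ with residue field $k$.

We claim that $\cO_F$ is henselian. As $\Gal_F$ is procyclic, $F$ has at most one extension of each degree $d$ in $\overline K$. A monic lift of an irreducible polynomial of degree $d$ over $k$ defines such an extension, and every prolongation of $\cO_F$ to it has residue degree $d$. By the fundamental inequality, the prolongation is unique. So $\cO_F$ has a unique prolongation $\cO$ to $\overline K$. Its residue field is an algebraic closure of $k$.

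Two henselian valuation rings of a field are comparable if their residue fields are not separably closed \cite[Theorem 4.4.2]{EP05}. A finite field has no nontrivial valuation. Hence $\cO_F$ is the only henselian valuation ring of $F$ with finite residue field.

Since $\sigma(F)=F$, it follows that $\sigma(\cO_F)=\cO_F$, and so $\sigma(\cO)=\cO$. Every nonzero element of the residue field of $\cO$ is the reduction of a root of unity of order prime to $p$. So condition (a) gives \eqref{frob}.

Finally, any valuation ring of $\overline K$ satisfying \eqref{frob} is stable under $\Gal_F$. Its intersection with $F$ is therefore henselian, and its residue field is finite because its elements satisfy $x^Q=x$. So this intersection is $\cO_F$, and the ring is $\cO$. This proves (ii).\qed

\subsection{Proof of Theorem \ref{main1} and Corollary \ref{cor}}
The prime divisors of $q^n-1$ do not divide $q$. So Theorem \ref{main2} applies to every Weil element of norm $q$ and shows that it is a Frobenius element. For number fields, the opposite implication is the theorem of Grothendieck recalled after Definition \ref{def}. This proves Theorem \ref{main1}.

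For the corollary, let $\sigma\in\Gal_K$ be a Weil element of norm $q$. By Theorem \ref{main2}, its restriction to $\overline\Q$ is a Frobenius element at a place above the prime $p$ dividing $q$. Take an elliptic curve over $\Q$ with split multiplicative reduction at $p$. The eigenvalues of $\sigma$ on its Tate module are $1$ and $q$, of weights $0$ and $2$.\qed

\end{document}
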